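\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{Div}

\title{The minimal energy and the onset of cavitation\\ in a neo-Hookean solid under arbitrary triaxial loads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the least value of $\int_\Omega|Du|^2\dd x$ among the incompressible deformations of a body $\Omega\subset\R^3$ with boundary values $u=Fx$, for every matrix $F$ with $J=\det F\ge1$. Cavities may open anywhere, in any number and with any shape. In terms of the singular values $\lambda_1\ge\lambda_2\ge\lambda_3$ of $F$, the answer per unit volume is
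\[
\lambda_1^2+\lambda_2^2+\frac{\lambda_3^2}{J}+\frac{2(J-1)}{\lambda_1}\Big(2+\log\frac{\lambda_1}{\lambda_2}\Big).
\]
This is the relaxed energy density of the neo-Hookean model with cavitation. It yields the exact elastic threshold for cavitation in every state of stress, of which the Gent--Lindley pressure is the hydrostatic case. The lower bound comes from a calibration built out of truncated null Lagrangians. The upper bound comes from laminates in which the cavities gather in layers and fibres.
\end{abstract}

\section{Introduction}

\subsection{Motivation}
Rubber under strong triaxial tension develops internal holes. Gent and Lindley \cite{GL} explained this phenomenon, called cavitation, as an elastic instability. In an incompressible neo-Hookean solid, with stored energy $\frac\mu2(|Du|^2-3)$, a small spherical void grows without bound when the hydrostatic tension reaches $5\mu/2$. Ball \cite{Ball} recast this as the minimization of the energy among discontinuous radial maps. If the unit ball is stretched by a factor $\lambda>1$, the incompressible radial map is
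\begin{equation}\label{radial}
u(x)=\big(|x|^3+\lambda^3-1\big)^{1/3}\frac{x}{|x|},\qquad \fint|Du|^2=6\lambda^2-\frac3\lambda .
\end{equation}

Real loads are seldom hydrostatic, and a real body may open many cavities, which interact. The basic problem that takes both facts into account is to find
\begin{equation}\label{problem}
\inf\Big\{\fint_\Omega|Du|^2\dd x:\ u\in Fx+H^1_0(\Omega,\R^3),\ \det Du=1\text{ a.e.}\Big\},
\end{equation}
possibly under an additional invertibility condition \cite{MS}. When $\det F>1$, the excess volume $(\det F-1)|\Omega|$ has to be taken up by cavities. By the scaling argument of Ball and Murat \cite{BM}, the infimum does not depend on $\Omega$. It is the $H^1$-quasiconvex envelope of the energy at $F$.

Earlier work treats parts of this problem. Sivaloganathan and Spector \cite{SS} used the isoperimetric inequality to prove radial symmetry of minimizers in a shell, that is, for one centred hole. Henao and Serfaty \cite{HS} studied the interaction of cavities for the energy $\int|Du|^p$ in $\R^n$ at the critical exponent $p=n$, and obtained upper and lower bounds for two cavities; see \cite{CH} for more than two. They left open the case $p<n$, which contains \eqref{problem}, observing that there is then no divergent term around which to expand. For compressible materials under hydrostatic stretch, lower bounds on the critical load are given in \cite{MSS,BZ,BD}. For general loads, criteria for the onset of cavitation have been derived by restricting the kinematics or the geometry of the defects, or by numerical computation \cite{HA,LIN,LNI,NS}. To our knowledge, no formula for \eqref{problem} had been proposed for general $F$. Our goal is to give one and prove it.

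\subsection{Method and main results: energy lower bound}
Throughout, $\Omega\subset\R^3$ is a bounded Lipschitz domain. For a matrix $F$ with $J=\det F\ge1$ and singular values $\lambda_1\ge\lambda_2\ge\lambda_3$, set
\begin{equation}\label{Q}
Q(F):=\lambda_1^2+\lambda_2^2+\frac{\lambda_3^2}{J}+\frac{2(J-1)}{\lambda_1}\Big(2+\log\frac{\lambda_1}{\lambda_2}\Big).
\end{equation}
Note that $Q(F)=|F|^2$ when $J=1$.

\begin{theorem}[Lower bound]\label{th:LB}
Let $\det F\ge1$. If $u\in Fx+H^1_0(\Omega,\R^3)$ and $\det Du=1$ a.e., then
\[
\fint_\Omega|Du|^2\dd x\ge Q(F).
\]
\end{theorem}

No invertibility is assumed, and nothing is assumed about the singularities of $u$. The theorem follows at once from the existence of a calibration.

\begin{proposition}\label{pr:cal}
Let $\det\bar F\ge1$. There is a Borel function $\Phi:\R^{3\times3}\to\R$, with $|\Phi(F)|\le C(1+|F|^2)$, such that
\begin{enumerate}
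\item[i)] $\fint_\Omega\Phi(Du)\ge Q(\bar F)$ for every $u\in\bar Fx+H^1_0(\Omega,\R^3)$;
\item[ii)] $\Phi(F)\le|F|^2$ whenever $\det F=1$.
\end{enumerate}
\end{proposition}

The determinant cannot be used directly in $\Phi$, because cavitation destroys the identity $\fint\det Du=\det\bar F$. We therefore replace $u$ by its $L^2$-projection onto the maps whose gradient lies in a bounded convex set $K$. The projection fills the cavities, so its determinant does detect their volume. This idea comes from the recent proof of the Iwaniec conjecture by Agazzi et al.\ \cite{A}, where one scalar component of a planar map is projected; see also the obstacle decomposition in \cite{OSS}. Here we project the whole map, and take for $K$ a set bounded by the cubic $|G|^2+\det G=4$. This gives a sharp inequality for a truncation of the $3\times3$ determinant (Proposition \ref{pr:basic}).

The function $\Phi$ is an integral, over the truncation level, of three families of such truncations. The first is isotropic, the second singles out the direction of greatest stretch, and the third is the planar function of \cite{A} on the cross-sections normal to that direction. Integrating over the level is modelled on the passage from \v Sver\'ak's function to Burkholder's \cite{BMS}. Most of the work lies in the pointwise inequality ii).

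\subsection{Method and main results: upper bound}
The lower bound is optimal for every $F$, and already among invertible maps.

\begin{theorem}[Upper bound]\label{th:UB}
Let $\det F\ge1$ and $\eta>0$. There is a map $u\in Fx+H^1_0(\Omega,\R^3)$, one-to-one a.e.\ and with values in $F\overline\Omega$, such that $\det Du=1$ a.e.\ and
\[
\fint_\Omega|Du|^2\dd x\le Q(F)+\eta .
\]
If $\Omega=(0,1)^3$ and $F$ is diagonal with positive entries, then $u$ can be chosen to open only finitely many cavities: it is a locally Lipschitz homeomorphism from $\overline\Omega$ minus finitely many points onto $F\overline\Omega$ minus finitely many disjoint convex polyhedra.
\end{theorem}

Hence the infimum \eqref{problem} equals $Q(F)$. The construction repeats one step. A region with average gradient $F$ is split into layers normal to the direction of least stretch. Some layers remain intact, and the others receive all of the excess volume. In this way the average stretches in the cavitating region pass through the stages
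\[
(\lambda_1,\lambda_2,\lambda_3)\ \to\ (\lambda_1,\lambda_2,\lambda_2)\ \to\ (\lambda_1,\lambda_1,\lambda_1)\ \to\ (T,T,T),\qquad T\to\infty .
\]
The first stage confines the cavities to layers, and the second to fibres along the direction of greatest stretch. The last has the same energy as \eqref{radial}. That laminates can reproduce the hollow sphere is known from \cite{I,LIN}. The cavities themselves are opened with the angle-preserving maps of \cite{HS}.

\subsection{Convergence results and the onset of cavitation}
For non-affine deformations, $Q$ is the effective energy density of the cavitating material.

\begin{theorem}[Relaxation]\label{th:rel}
\begin{enumerate}
\item[i)] If $u_j\rightharpoonup u$ in $H^1(\Omega,\R^3)$, with $\det Du_j=1$ and $\det Du\ge1$ a.e., then
\[
\liminf_{j\to\infty}\int_\Omega|Du_j|^2\ge\int_\Omega Q(Du).
\]
\item[ii)] If $u$ is a $C^1$ diffeomorphism of a neighbourhood of $\overline\Omega$ with $\det Du>1$, there are maps $u_j\in u+H^1_0(\Omega,\R^3)$, one-to-one a.e.\ and with $\det Du_j=1$ a.e., such that $u_j\rightharpoonup u$ in $H^1$ and $\int_\Omega|Du_j|^2\to\int_\Omega Q(Du)$.
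\end{enumerate}
\end{theorem}

Consider now a homogeneous state $F_0$ with $\det F_0=1$, stretches $\lambda_1\ge\lambda_2\ge\lambda_3$ and pressure $\mu q$. Its Piola stress is $S=\mu(F_0-q\cof F_0)$, and its principal Cauchy stresses are $t_i=\mu(\lambda_i^2-q)$. We call the state \emph{stable against cavitation} if, to first order, no pattern of cavities costs less energy than the work that the stress supplies. By Theorems \ref{th:LB} and \ref{th:UB}, this means
\[
\tfrac\mu2\big(Q(F)-Q(F_0)\big)\ge S\cdot(F-F_0)-o(|F-F_0|)\qquad\text{as }F\to F_0,\ \det F\ge1 .
\]

\begin{corollary}\label{co}
The state is stable against cavitation if and only if its least principal stress satisfies
\begin{equation}\label{crit}
t_3\le\mu\Big(\frac{\lambda_3^2}{2}+\frac{2+\log(\lambda_1/\lambda_2)}{\lambda_1}\Big).
\end{equation}
\end{corollary}

At $F_0=I$ the threshold is $5\mu/2$. After a uniaxial stretch $\lambda\ge1$ it is $\mu(5+3\log\lambda)/(2\lambda)$, and after an equibiaxial stretch it is $\mu(2\lambda^{-1}+\frac12\lambda^{-4})$. Both tend to zero as $\lambda\to\infty$.

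\subsection{Additional comments and remarks}
First, $Q(\lambda I)=6\lambda^2-3/\lambda$. Thus the case $F=\lambda I$ of Theorem \ref{th:LB} says that \eqref{radial} is a global minimizer. For this load it confirms the expectation in \cite{HS} that, when $p<n$, the body gains nothing by opening several cavities. For other loads our test maps use many cavities. We do not prove that this is necessary.

Second, the logarithm in \eqref{Q} is the one found in \cite{HS}. The quantity $(J-1)/\lambda_1$ is the cavity area per unit area of cross-section. The planar critical model charges $2|\log\ep|$ for each unit of cavity area, where $\ep$ is an imposed core radius. In three dimensions the material selects the cut-off itself, and $\lambda_2/\lambda_1$ plays the role of $\ep$.

Third, the closed-form approximation of \cite{LNI} for isotropically distributed defects is $\prod_i(t_i-\frac32\mu)=\mu^3$, that is, $t_3=\mu(\frac32+\lambda_3^2)$. Since
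\[
2+\log(\lambda_1^2\lambda_3)\le2\lambda_1\sqrt{\lambda_3}\le\tfrac12\lambda_1(3+\lambda_3^2),
\]
the threshold \eqref{crit} is strictly lower, except at $F_0=I$. Our model has no surface energy and allows defects everywhere, so \eqref{crit} is the threshold for the least favourable arrangement of point defects.

\subsection{Plan of the paper}
Section \ref{se:not} fixes the notation and recalls the facts we use. In Section \ref{se:basic} we prove the inequality for the truncated determinant. In Section \ref{se:cal} we build the calibration and prove Theorem \ref{th:LB}, postponing the pointwise estimate to Section \ref{se:point}. Theorem \ref{th:UB} is proved in Section \ref{se:UB}, and Theorem \ref{th:rel} and Corollary \ref{co} in Section \ref{se:rel}.

\section{Notation and preliminaries}\label{se:not}

\subsection{General notation}
We write $A\cdot B=\tr(A^TB)$, $|A|$ for the corresponding norm, and $\|A\|$ for the operator norm. For a scalar $c$, $A-c$ means $A-cI$. The lower right $2\times2$ block of a $3\times3$ matrix $A$ is $A'$. For $f\in\R^3$ we set $\sigma_1(f)=f_1+f_2+f_3$ and $\sigma_2(f)=f_1f_2+f_1f_3+f_2f_3$. In formulas with indices $i,j,l$, these are $1,2,3$ in some order.

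An inequality of the form $\fint_\Omega\Phi(Du)\ge\text{const}$, for all $u\in\bar Fx+H^1_0(\Omega)$, holds on every Lipschitz domain once it holds on one. Indeed, any domain can be filled, up to a null set, with disjoint scaled copies of any other. We may therefore prove such inequalities on the unit cube, and regard $u-\bar Fx$ as periodic.

\subsection{Signed singular values}
Every $A\in\R^{3\times3}$ can be written as $R_1\diag(f)R_2$ with $R_1,R_2\in SO(3)$ and $f_1\ge f_2\ge|f_3|$. We call $f=f(A)$ the signed singular values of $A$. Then $\cof A=R_1\diag(f_jf_l)R_2$. We use two results from \cite{DM}. The first is the inequality
\begin{equation}\label{vN}
A\cdot B\le\sum_if_i(A)f_i(B),
\end{equation}
which gives $\sigma_1(f(A))=\max_{R\in SO(3)}A\cdot R$. The second is that a function of $A$ invariant under $SO(3)\times SO(3)$ is convex if its restriction to diagonal matrices is convex.

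Given $F$ and $c\ge0$, we define the \emph{$c$-shifted stretches} $\ell$ and two associated numbers:
\[
\ell_i:=f_i(F-c)+c,\qquad\rho:=\sigma_1(\ell)-\tr F,\qquad J_\ell:=\ell_1\ell_2\ell_3 .
\]
The number $\rho$ measures the rotation contained in $F-c$.

\begin{lemma}\label{le:shift}
If $\det F>0$, then $\ell_3>0$, $\rho\ge0$, and
\[
|F|^2=|\ell|^2-2c\rho,\qquad0\le J_\ell-\det F\le c\,\ell_1\rho .
\]
Moreover, $\ell_1$ and $\sigma_1(\ell)$ are nondecreasing functions of $c$.
\end{lemma}

\begin{proof}
Let $F-c=R_1\diag(f)R_2$. If $f_3\ge0$, then clearly $\ell_3>0$. If $f_3<0$, then $F-s$ is singular for some $s\in(0,c)$, so $|f_3|\le c-s$ and again $\ell_3>0$. The formula for $|F|^2$ follows by expanding $|(F-c)+c|^2$.

By the quaternion parametrization, the rotation $R=R_2R_1$ satisfies $1-R_{ii}=p_j+p_l$ for some $p_1,p_2,p_3\ge0$. Since $\tr(F-c)=\sum_iR_{ii}f_i$ and $\tr\cof(F-c)=\sum_iR_{ii}f_jf_l$, we find
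\[
\rho=\sum_ip_i(f_j+f_l),\qquad J_\ell-\det F=c\sum_ip_i\,\ell_i(f_j+f_l).
\]
The inequalities follow because $f_j+f_l\ge0$. Finally, $\ell_1=c+\|F-c\|$ and $\sigma_1(\ell)=\max_{R\in SO(3)}[F\cdot R+c(3-\tr R)]$ are nondecreasing in $c$.
\end{proof}

\subsection{\v Sver\'ak's function}
For $A\in\R^{2\times2}$ let
\[
L(A):=\det A\quad\text{if }\|A\|\le1,\qquad L(A):=\max_{R\in SO(2)}A\cdot R-1\quad\text{if }\|A\|>1 .
\]
By \cite[Theorem 1]{A}, for every $A$ and every smooth periodic $\varphi$,
\begin{equation}\label{L}
\int_{(0,1)^2}L(A+D\varphi)\dd x\ge L(A).
\end{equation}
Since $L$ is Lipschitz, this extends to periodic $\varphi\in H^1$.

\section{Lower bounds}

\subsection{The truncated determinant}\label{se:basic}
For $A\in\R^{3\times3}$, with $f=f(A)$, set
\[
\Sigma(A):=\max\{\sigma_1(f),|f|\}.
\]
The maximum equals $\sigma_1(f)$ when $\sigma_2(f)\ge0$, and $|f|$ otherwise. Let $\kappa(A)$ be the largest real root of the cubic $\pi(k):=k^2\Sigma(A)-2k^3-\det A$. For $k>0$ define
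\begin{equation}\label{Lambda}
\Lambda_k(A):=\begin{cases}\det A&\text{if }k\ge\kappa(A),\\ k^2\Sigma(A)-2k^3&\text{if }k<\kappa(A).\end{cases}
\end{equation}
Since $\pi\le0$ beyond its largest root,
\begin{equation}\label{outer}
\Lambda_k(A)\ge k^2\Sigma(A)-2k^3\ge k^2\tr A-2k^3 .
\end{equation}

\begin{proposition}\label{pr:basic}
If $\|\bar F\|\le k$ and $u\in\bar Fx+H^1_0(\Omega,\R^3)$, then $\fint_\Omega\Lambda_k(Du)\ge\det\bar F$.
\end{proposition}

The proof uses the set
\[
K:=\{G\in\R^{3\times3}:\ \|G\|\le2,\ |G|^2+\det G\le4\},
\]
which contains every $G$ with $\|G\|\le1$.

\begin{lemma}\label{le:K}
The set $K$ is convex. If $G\in\partial K$ and $T=\frac12(G+\cof G)$, then
\[
G\cdot T=2+\det G,\qquad A\cdot T\le\Sigma(A)\quad\text{for all }A .
\]
\end{lemma}

\begin{proof}
A diagonal matrix $\diag(g)$ lies in $K$ exactly when the symmetric matrix with diagonal entries $1$ and off-diagonal entries $-g_i/2$ is positive semidefinite. This is a convex condition, so the gauge of $K$ is convex by \cite{DM}.

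On $\partial K$ that symmetric matrix is singular. Hence $|G|^2+\det G=4$, which gives the formula for $G\cdot T$. Being the Gram matrix of three coplanar unit vectors, it also gives $g_i=-2\cos\alpha_i$ with $\alpha_1+\alpha_2+\alpha_3=0$. Therefore $\frac12(g_i+g_jg_l)=\cos(\alpha_j-\alpha_l)$. Thus the signed singular values of $T$ have the form $\cos\phi_i$ with $\phi_1+\phi_2+\phi_3=0$, a form preserved by permutations and by pairs of sign changes. By \eqref{vN} it remains to show that $\sum_if_i\cos\phi_i\le\Sigma(A)$.

Suppose that $\sigma_2(f)\ge0$. We can write $2-2\cos\phi_i=|z_i|^2$, where the $z_i\in\mathbb C$ are the sides of a triangle, $z_3=-z_1-z_2$. As a form in $(z_1,z_2)$, the sum $\sum f_i|z_i|^2$ has diagonal entries $f_1+f_3,\ f_2+f_3\ge0$ and determinant $\sigma_2(f)$. So it is nonnegative, and $\sum f_i\cos\phi_i\le\sigma_1(f)$.

Suppose that $\sigma_2(f)<0$. Then $-f_2\le f_3<f_3^0:=-f_1f_2/(f_1+f_2)$. The sum is linear in $f_3$, so it suffices to bound it at the two endpoints by
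\[
f_1+\frac{f_2^2}{f_1+f_2}=\sigma_1(f_1,f_2,f_3^0)=|(f_1,f_2,f_3^0)|\le|f| .
\]
At $f_3^0$ this is the previous case. At $-f_2$, with $s=|\sin(\phi_1/2)|$, the sum is at most $f_1(1-2s^2)+2f_2s\le f_1+f_2^2/(2f_1)$.
\end{proof}

\begin{lemma}\label{le:root}
We have $\kappa(A)\ge\max\{f_2,f_1/2\}$, and $\kappa(A)\le f_1$ if $\sigma_2(f)\ge0$. If $A\in K$, then $\Lambda_1(A)\ge\det A$.
\end{lemma}

\begin{proof}
First, $\pi(f_2)\ge f_2(f_1-f_2)(f_2-f_3)\ge0$. If $f_1\ge2f_2$, then also $\pi(f_1/2)\ge\frac14f_1[f_1(f_2+f_3)-4f_2f_3]\ge0$. This gives the lower bound on $\kappa$. If $\sigma_2(f)\ge0$, then $\pi(f_1)=-f_1(f_1-f_2)(f_1-f_3)\le0$ and $\pi'<0$ beyond $f_1$, which gives the upper bound.

For the last claim we must show that $\pi(1)\ge0$ when $\kappa>1$. On $[0,\infty)$ the cubic first increases and then decreases, so $\pi\ge0$ on $[f_2,\kappa]$. This settles the case $f_2\le1$. If $f_2>1$, then $|f|^2+f_1f_2f_3\le4$ forces $f_2f_3\le1$, and
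\[
\pi(1)\ge(f_1-1)(1-f_2f_3)+(f_2-1)(1-f_3)\ge0 .\qedhere
\]
\end{proof}

In particular $\kappa(A)$ is comparable to $|A|$, and so
\begin{equation}\label{growth}
|\Lambda_k(A)|\le C\min\{k^2|A|,\,|A|^3\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:basic}]
By scaling we take $k=1$, so $\bar F\in K$. We work on the unit torus, with $u=\bar Fx+\varphi$.

\emph{Step 1: projection.} For $\eta>0$ let $\psi$ minimize the convex, coercive functional
\[
\int|\psi-\varphi|^2+\eta^{-1}\dist^2(\bar F+D\psi,K)
\]
among periodic $H^1$ maps. Let $G=G_\eta$ be the nearest point to $\bar F+D\psi$ in $K$, and let $S=\eta^{-1}(\bar F+D\psi-G)$. Comparison with $\psi=0$ shows that $\bar F+D\psi-G\to0$ in $L^2$ as $\eta\to0$.

The Euler--Lagrange equation is $\psi-\varphi=\Div S$. Let $\delta$ denote a difference quotient. As $S$ belongs to the normal cone of $K$ at $G$, we have $\delta S\cdot\delta G\ge0$. Hence
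\[
\int\delta(\varphi-\psi)\cdot\delta\psi=\int\delta S\cdot\delta D\psi\ge\eta\int|\delta S|^2 .
\]
It follows that $S\in H^1$ and that $\int(D\varphi-D\psi)\cdot D\psi\ge0$. The latter gives
\begin{equation}\label{mono}
\liminf_{\eta\to0}\int(Du-G)\cdot G\ge0 .
\end{equation}
Since $S\in H^1$, we have $\Div S=0$ a.e.\ on $\{S=0\}$. So $\psi=\varphi$, and then $D\psi=D\varphi$, a.e.\ on this set. Thus at a.e.\ point either $G=Du$ or $G\in\partial K$.

\emph{Step 2: null Lagrangians.} Let $\tilde G$ be the $L^2$-orthogonal projection of $G$ onto the fields of the form $\bar F+D\chi$ with $\chi$ periodic. Then $\|\tilde G-G\|_{L^2}\le\|\bar F+D\psi-G\|_{L^2}\to0$. The fields $G$ are uniformly bounded, so $\tilde G$ is bounded in every $L^p$, $p<\infty$, by the boundedness of the Riesz transforms. Hence $\tilde G-G\to0$ in $L^4$. We have $\int\det\tilde G=\det\bar F$, and $\int Du\cdot\cof\tilde G=3\det\bar F$ by Piola's identity. Therefore
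\begin{equation}\label{null}
\int\det G\to\det\bar F,\qquad\int(Du-G)\cdot\cof G\to0 .
\end{equation}

\emph{Step 3: conclusion.} Almost everywhere,
\[
\Lambda_1(Du)\ge\det G+\tfrac12(Du-G)\cdot(G+\cof G).
\]
Where $G=Du$ this is Lemma \ref{le:root}. Where $G\in\partial K$ it follows from \eqref{outer} and Lemma \ref{le:K}. We integrate and use \eqref{mono} and \eqref{null}.
\end{proof}

\subsection{The calibration: proof of Theorem \ref{th:LB}}\label{se:cal}
It is convenient to rescale. Let $\bar F$ have singular values $\lambda_i$, and set $m=\lambda_1^{3/2}\ge1$. We rotate the domain and the target, and multiply all maps by $\lambda_1^{1/2}$. The constraint becomes $\det F=m$, and the boundary datum becomes
\[
\bar F=\diag(m,t,\tau),\qquad m\ge t\ge\tau,\quad t\tau\ge1 .
\]
The value to be obtained, which is $\lambda_1$ times \eqref{Q}, becomes
\begin{equation}\label{Qm}
Q_m(t,\tau):=m^2+t^2+\frac\tau t+2(t\tau-1)\Big(2+\log\frac mt\Big).
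\end{equation}
Define $w\in[0,1)$ and $c\in[\frac23,1)$ by
\begin{equation}\label{c}
w:=1-\frac1m,\qquad\frac2c:=3-w^2=2+\frac2m-\frac1{m^2}.
\end{equation}
Since $(3-w^2)^3\ge27(1-w^2)$, we have
\begin{equation}\label{mc}
m\ge\tfrac{27}8(1+w)c^3 .
\end{equation}

The three families of truncations are
\begin{align*}
X_h(F)&:=\Lambda_{h-c}(F-c),&&h\ge m,\\
Y_h(F)&:=h\Lambda_1\big(H^{-1/2}FH^{-1/2}\big)+\Big(1-\frac hm\Big)F_{11},\quad H=\diag(m,h,h),&&1\le h\le m,\\
Z_h(F)&:=F_{11}-h+\frac1h\Big[\big(h-\tfrac12\big)^2L\Big(\frac{F'-\frac12}{h-\frac12}\Big)+\tfrac12\tr F'-\tfrac14\Big],&&1\le h\le m .
\end{align*}
Their weights are given by
\[
\nu(h):=\frac{2(h-1)}{h^2},\qquad\gamma(h):=\frac{2-mh^{-3}}{h-c},\qquad\omega(h):=-\gamma'(h)=\frac{2-4mh^{-3}+3mch^{-4}}{(h-c)^2}.
\]
For $h\ge m$ we have $\omega\ge0$, because $2h^4-4mh+3mc\ge2h(h^3-2h+1)\ge0$. Also, $\int_h^\infty\omega=\gamma(h)$, and $\gamma(m)=2/(cm)$ by \eqref{c}. We will use the functions
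\[
v(h):=h+\frac1h-2,\qquad\alpha(h):=\int_1^h\nu=2\log h+\frac2h-2,
\]
and the identity $(1+h)\nu=2v'$. The calibration is
\begin{equation}\label{cal}
\cC(F):=\Big(6-\frac{2c}m\Big)\tr F+\int_m^\infty X_h(F)\,\omega\dd h+\int_1^m\big(Y_h(F)+hZ_h(F)\big)\nu\dd h+C_m ,
\end{equation}
where the constant $C_m$ is fixed below. The weights were found by requiring $\cC(F)=|F|^2$ at the gradients that occur in the construction of Section \ref{se:UB}. By \eqref{growth} the integrals converge absolutely and $|\cC(F)|\le C(1+|F|^2)$. For $\ell\in\R^3$ put
\[
\cS_h(\ell):=\sigma_1(\ell)-2h+\frac1h(h-\ell_2)_+(h-\ell_3).
\]

\begin{lemma}\label{le:mean}
For a suitable $C_m$, every $u\in\bar Fx+H^1_0(\Omega,\R^3)$ satisfies $\fint_\Omega\cC(Du)\ge Q_m(t,\tau)$.
\end{lemma}

\begin{proof}
Since $\tau\ge1/m$ and $2c\le m+1/m$, we have $\|\bar F-c\|\le m-c$. So Proposition \ref{pr:basic} gives $\fint X_h(Du)\ge\det(\bar F-c)$.

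Next, $\fint Y_h(Du)\ge\cS_h(m,t,\tau)$. For $h\ge t$ this is Proposition \ref{pr:basic} applied to $H^{-1/2}u(H^{-1/2}x)$. For $h<t$ it follows from \eqref{outer}.

Finally, we apply \eqref{L} on almost every cross-section $\{x_1=\text{const}\}$ of the cube. This gives $\fint Z_h(Du)\ge Z_h(\bar F)=\cS_h(m,t,\tau)$.

It remains to choose $C_m$ so that
\begin{equation}\label{id}
\Big(6-\frac{2c}m\Big)(m+t+\tau)+\frac{2(m-c)(t-c)(\tau-c)}{cm}+\int_1^m\cS_h(m,t,\tau)\,2v'\dd h+C_m=Q_m(t,\tau)
\end{equation}
for all $t\in[1,m]$ and $\tau\in\R$. This is possible because, by \eqref{c}, both sides have the partial derivatives
\[
\partial_\tau=4t+\frac1t+2t\log\frac mt,\qquad\partial_t=2t+\frac2t+\tau\Big(2-\frac1{t^2}+2\log\frac mt\Big).\qedhere
\]
\end{proof}

\begin{proposition}\label{pr:point}
If $\det F=m$, then $\cC(F)\le|F|^2$.
\end{proposition}

After undoing the rescaling, Lemma \ref{le:mean} and Proposition \ref{pr:point} give Proposition \ref{pr:cal}, and hence Theorem \ref{th:LB}.

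\subsection{The pointwise estimate}\label{se:point}
This section proves Proposition \ref{pr:point}. We first remove the dependence of $Y_h$ and $Z_h$ on the coordinate frame.

\begin{lemma}\label{le:frame}
Let $\det F=m$ and $1\le h\le m$. Let $\ell$ and $\rho$ correspond to any shift $c'\ge\frac12$. Then
\[
Y_h(F)\le\max\Big\{\frac1h+\Big(1-\frac hm\Big)\ell_1,\ \sigma_1(\ell)-2h\Big\},\qquad Z_h(F)\le\cS_h(\ell)-\frac\rho{2h}.
\]
\end{lemma}

\begin{proof}
The matrix $\tilde F=H^{-1/2}FH^{-1/2}$ has determinant $h^{-2}>0$. So $\Lambda_1(\tilde F)$ equals either $h^{-2}$, or $\tilde F\cdot R-2$ for some rotation $R$. In the first case we use $F_{11}\le\|F\|\le\ell_1$. In the second,
\[
Y_h(F)=F\cdot(PRP+I-P^2)-2h,\qquad P=\diag\big(\sqrt{h/m},1,1\big).
\]
By the Cauchy--Schwarz inequality $\|PRP+I-P^2\|\le1$. Hence $Y_h(F)+2h$ is at most the sum of the singular values of $F$, which is at most $\sigma_1(\ell)$ by Lemma \ref{le:shift}.

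We turn to $Z_h$. Suppose first that $\|F'-\frac12\|>h-\frac12$. Then, for a rotation $R$ about $e_1$,
\[
hZ_h(F)+2h^2=(h-\tfrac12)\big[(F-\tfrac12)\cdot R+\tfrac32\big]+\tfrac12\tr F .
\]
By Lemma \ref{le:shift} the bracket is at most $\sigma_1(\ell)$. So the right-hand side is at most $h\sigma_1(\ell)-\rho/2$, as required.

Suppose now that $\|F'-\frac12\|\le h-\frac12$. Then $hZ_h(F)+2h^2=\Psi(h)$, where $\Psi(s):=sF_{11}+\det F'+s^2$. Let $A=F-c'$, $f=f(A)$ and $k\ge f_2$. The number $kf_1+f_2f_3$ dominates the other two numbers $kf_i+f_jf_l$ in absolute value, since $(f_1\pm f_2)(k\pm f_3)\ge0$ and $(f_1\pm f_3)(k\pm f_2)\ge0$. Hence $(kA+\cof A)_{11}\le kf_1+f_2f_3$. With $s=k+c'$ this reads
\[
\Psi(s)\le s\sigma_1(\ell)+(s-\ell_2)(s-\ell_3)-c'\rho\qquad\text{for }s\ge\ell_2 .
\]
This proves the claim if $h\ge\ell_2$. If $h<\ell_2$, consider
\[
\frac{\Psi(s)-s\sigma_1(\ell)+\rho/2}{s-\frac12}=F_{11}-\sigma_1(\ell)+1+\big(s-\tfrac12\big)+\frac{\det(F'-\frac12)}{s-\frac12}.
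\]
This function is nondecreasing for $s\ge h$, because $\det(F'-\frac12)\le(h-\frac12)^2$. It is nonpositive at $s=\ell_2$, and therefore also at $s=h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:point}]
Let $\Delta:=|F|^2-\cC(F)$. We distinguish two cases, according to whether the functions $X_h$ are truncated at $F$.

\medskip\noindent\emph{Step 1: the case $\kappa(F-c)\le m-c$.}
Here $X_h(F)=\det(F-c)$ for all $h\ge m$. The first two terms of \eqref{cal} therefore add up to $6\tr F-\frac2m\tr\cof F$, plus a constant.

In this step $\ell$ and $\rho$ correspond to the shift $\frac12$. Put
\[
x:=\frac{\ell_1}m,\qquad\xi:=x-1,\qquad y:=x+\ell_2+\ell_3-3,\qquad r:=\ell_2\ell_3-\frac1x=\frac{J_\ell-m}{\ell_1}.
\]
By Lemma \ref{le:shift}, $0\le2r\le\rho$. It follows that $x\ge1/m$, and that $y\ge0$ by the inequality of arithmetic and geometric means. By Lemmas \ref{le:shift} and \ref{le:root}, $\ell_1\le c+\|F-c\|\le c+2\kappa(F-c)\le2m$, so $x\le2$. We also have
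\[
|F|^2=|\ell|^2-\rho,\qquad\tr F=\sigma_1(\ell)-\rho,\qquad\tr\cof F=\sigma_2(\ell)-2mxr-\rho/2 .
\]
The last identity comes from expanding $\det(F-\frac12)=\prod(\ell_i-\frac12)$. In the present variables, Lemma \ref{le:frame} reads
\begin{align*}
Y_h&\le\frac1h+(m-h)x+\big(y-v(h)+\xi(h-1)\big)_+,\\
hZ_h&\le mxh-h^2+\ell_2\ell_3-\frac\rho2+\mathbf 1_{\{h<\ell_2\}}\Big(h\big(y-v(h)\big)-\xi(h-1)-r-\frac{\xi^2}x\Big).
\end{align*}
Let $I_1$ and $I_2$ be the integrals over $[1,m]$, against $\nu$, of the last terms in these two lines. Then
\begin{multline*}
\Delta\ge|\ell|^2-6\sigma_1(\ell)+\frac2m\sigma_2(\ell)-4xr+\Big(5-\frac1m+\frac{\alpha(m)}2\Big)\rho\\
-\big(2m^2-6m+4+2\log m\big)x-\alpha(m)\ell_2\ell_3-I_1-I_2+\text{const}.
\end{multline*}
The constant depends only on $m$. By \eqref{id} with $t=\tau=1$, the right-hand side vanishes at $\ell=(m,1,1)$, $\rho=0$. Using $\rho\ge2r$ and collecting terms, we obtain
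\begin{equation}\label{D1}
\Delta\ge E\xi^2+y^2+(8-4x)r-I_1-I_2,\qquad E:=m^2-1-\frac{2\log m}x .
\end{equation}

The function $y-v(h)+\xi(h-1)$ is concave in $h$ and nonnegative at $h=1$. So $I_1$ is its integral against $\nu$ over some interval $[1,s]$, with $s\le m$. Let $s'$ be the point of $[1,m]$ nearest to $\ell_2$, and set $\beta(h):=\int_1^hh'\nu(h')\dd h'$ and $\chi:=\beta-\alpha$. Then
\[
I_1+I_2\le\big(\alpha(s)+\beta(s')\big)y-\int_1^sv\nu-\int_1^{s'}hv\nu+\xi\big(\chi(s)-\chi(s')\big)-\frac{\alpha(s')}x\xi^2 .
\]
We insert this in \eqref{D1}, drop $(8-4x)r\ge0$, and minimize in $y$:
\begin{equation}\label{D2}
\Delta\ge\Big(E+\frac{\alpha(s')}x\Big)\xi^2-\xi\big(\chi(s)-\chi(s')\big)+V,
\end{equation}
where
\[
V:=\int_1^sv\nu+\int_1^{s'}hv\nu-\frac{(\alpha(s)+\beta(s'))^2}4 .
\]
Since $\alpha+\beta=2v$, we have $V=0$ when $s=s'$, and $\partial_sV=\frac12\nu(s)(\beta(s)-\beta(s'))$. Therefore
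\[
V=\frac12\int_{s'}^s\!\int_{s'}^hh'\,\nu(h)\nu(h')\dd h'\dd h\ge0 .
\]
On the other hand,
\[
\big(\chi(s)-\chi(s')\big)^2=2\int_{s'}^s\!\int_{s'}^h(h-1)(h'-1)\,\nu(h)\nu(h')\dd h'\dd h\le4\,v(\max\{s,s'\})\,V .
\]
So the right-hand side of \eqref{D2} is nonnegative whenever $E+\alpha(s')/x\ge v(\max\{s,s'\})$.

The function $\zeta(h):=v(h)-\alpha(h)=h-1/h-2\log h$ is nonnegative and increasing for $h\ge1$. If $x\ge1$, then $E\ge m^2-1-(m-1/m)\ge v(m)$, and we are done. If $x<1$, then $E\ge m\zeta(m)\ge0$, because $x\ge1/m$. If moreover $s\ge s'$, all three terms in \eqref{D2} are nonnegative. If instead $s<s'$, then $E+\alpha(s')/x\ge\zeta(s')+\alpha(s')=v(s')$. Thus $\Delta\ge0$ in every case.

\medskip\noindent\emph{Step 2: reduction of the case $\kappa(F-c)>m-c$.}
From now on $\ell$ and $\rho$ correspond to the shift $c$, and $f=f(F-c)$. Put
\[
k:=\kappa(F-c),\qquad h:=k+c>m,\qquad z:=\frac{\det(F-c)}{k^2},\qquad\tau:=z+c,\qquad N:=|f|^2-2k^2-z^2 .
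\]
By the definition of $\kappa$, we have $\Sigma(F-c)=2k+z$. Consequently $\sigma^*:=2h+\tau\ge\sigma_1(\ell)$ and $\rho^*:=\sigma^*-\tr F\ge\rho$. Expanding the products gives
\begin{equation}\label{ht}
h^2\tau-J_\ell=c\big(k^2+2kz-\sigma_2(f)\big)+c^2\big(\sigma^*-\sigma_1(\ell)\big).
\end{equation}
We claim that $h^2\tau\ge J_\ell$, and hence $h^2\tau\ge m$.

If $\sigma_2(f)\ge0$, then $\sigma_1(f)=2k+z$. The numbers $d:=f_1-k$, $b:=k-f_2$ and $b':=k-f_3$ satisfy $0\le d\le k$ and $0\le b\le b'$, by Lemma \ref{le:root}. Expanding the symmetric functions of the $f_i-k$, we find
\begin{equation}\label{N}
\frac N2=k^2+2kz-\sigma_2(f)=\frac{dbb'}k=d(b+b')-bb' .
\end{equation}
So $h^2\tau=J_\ell+cN/2\ge J_\ell$.

If $\sigma_2(f)<0$, then $z<0$ and $|f|=2k+z\le2k$. By \eqref{mc}, $J_\ell\ge m\ge3c^3$. Hence
\[
k^2z=J_\ell-c\sigma_2(f)-c^2\sigma_1(f)-c^3\ge2c^3-c^2|f|\ge-\frac{|f|^3}{27}.
\]
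Thus $z\ge-k/2$, and the claim follows from \eqref{ht}.

Now let $1\le s\le m$. The function $s\mapsto\frac1s+(1-\frac sm)\ell_1+2s$ is convex. At $s=1$ it is at most $\sigma_1(\ell)$, because $\ell_1/m+\ell_2+\ell_3\ge3$. At $s=m$ it equals $2m+1/m\le2h+m/h^2\le\sigma^*$. So Lemma \ref{le:frame} gives
\[
Y_s\le\sigma^*-2s,\qquad sZ_s\le s(\sigma^*-2s)+(s-\ell_2)_+(s-\ell_3)-\rho^*/2 .
\]
Therefore
\[
\cC(F)\le\mathcal R(h,\tau)+\mathcal I-\Big(6-\frac{2c}m+\frac{\alpha(m)}2\Big)\rho^*,\qquad\mathcal I:=\int_1^m(s-\ell_2)_+(s-\ell_3)\,\nu\dd s,
\]
where
\begin{multline*}
\mathcal R(h,\tau):=\Big(6-\frac{2c}m\Big)\sigma^*+\int_m^h\big[(s-c)^2(\sigma^*-3c)-2(s-c)^3\big]\omega\dd s\\
+\gamma(h)(h-c)^2(\tau-c)+\int_1^m(\sigma^*-2s)\,2v'\dd s+C_m .
\end{multline*}
We claim that
\[
\mathcal R(h,\tau)=2h^2+4h\tau+\frac{m\tau}{h^2}-\frac{4m}h .
\]
For $h=m$ this is \eqref{id} with $t=m$. By \eqref{c} and the formula for $\omega$,
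\[
6-\frac{2c}m+2v(m)+\int_m^h(s-c)^2\omega\dd s=2h+\frac{2m}{h^2}+c\Big(2-\frac m{h^3}\Big).
\]
It follows that both sides of the claim have the same $h$-derivative, namely $4h+4m/h^2+2(2-m/h^3)\tau$.

Next, $|F|^2=2h^2+\tau^2+N-2c\rho^*$. Since $c\le1$,
\[
6-\frac{2c}m-2c+\frac{\alpha(m)}2\ge c\Big(3+\frac5m-\frac3{m^2}+\log m\Big)\ge5c .
\]
For the last inequality, note that the bracket has derivative $(m-2)(m-3)/m^3$, equals $5$ at $m=1$, and exceeds $5$ at $m=3$. Altogether,
\[
\Delta\ge N+\Big(\tau-\frac m{h^2}\Big)(\tau-4h)+5c\rho^*-\mathcal I .
\]

We now measure lengths in units of $h$. That is, we divide $k,z,\tau,\ell,d,b,b',\rho^*$ by $h$, we divide $\Delta,N,\mathcal I$ by $h^2$, and we divide $J_\ell$ by $h^3$, keeping the same letters. We write $\ep:=c/h$ and $M:=m/h^3\le1$. Then $k=1-\ep$ and
\begin{equation}\label{D3}
\Delta\ge N+(\tau-M)(\tau-4)+5\ep\rho^*-\mathcal I,\qquad M\ge\tfrac{27}8(1+w)\ep^3,\qquad\ep\le\tfrac23 .
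\end{equation}

\medskip\noindent\emph{Step 3: conclusion when $\sigma_2(f)\ge0$.}
Let $j:=J_\ell-M\ge0$. Then $\tau-M=j+\ep N/2$, and $\ep\rho^*\ge j/(1+d)$ by Lemma \ref{le:shift}. So \eqref{D3} gives
\begin{equation}\label{D4}
\Delta\ge\vartheta N-\mathcal I+j^2+j(M+\ep N-g),\qquad\vartheta:=1-2\ep+\frac{\ep M}2,\qquad g:=\frac{4d-1}{1+d}.
\end{equation}
We need two lower bounds on $\vartheta$. Since $\gamma$ is nonincreasing, $\vartheta=k(1-c\gamma(h)/2)\ge kw$. Since $1-2\ep+\frac{27}{16}\ep^4=(1-\frac32\ep)^2(1+\ep+\frac34\ep^2)$, we also have
\begin{equation}\label{vt}
\sqrt\vartheta\ge(1-\tfrac32\ep)(1+\tfrac12\ep)=1-\ep-\tfrac34\ep^2 .
\end{equation}
In the integrand of $\mathcal I$, before rescaling, $(s-\ell_3)\nu=2(1-1/s)(1-\ell_3/s)\le2w(1-\ell_3/h)$ for $s\ge\ell_2$. Hence $\mathcal I\le wb^2b'$.

If $d=0$, then \eqref{N} gives $N=bb'=0$, and \eqref{D4} gives $\Delta\ge0$. Let $d>0$. Then $b>0$: otherwise \eqref{N} would give $b=b'=0$, so that $\pi'(k)>0$, and $k$ would not be the largest root of $\pi$. By \eqref{N}, the harmonic mean of $b$ and $b'$ equals $k\theta$, where
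\[
\theta:=\frac{2d}{k+d}\in(0,1].
\]
Thus $b\le k\theta$ and $bb'\ge k^2\theta^2$. With $\psi:=\theta^2/(2-\theta)$, this gives
\[
\mathcal I\le\vartheta\theta\,bb'=\Big(1-\frac\theta2\Big)\vartheta N,\qquad N\ge2k^2\theta\psi .
\]
By \eqref{D4} it now suffices to prove that $g\le M+\ep N+\sqrt{2\theta\vartheta N}$. We have
\begin{gather*}
g\le\frac{4d^2}{1+d}=2k\psi\,\frac{k+d}{1+d}\le k\psi(2-\ep),\\
M\ge k\psi(3-2\theta)M,\qquad\sqrt{2\theta\vartheta N}\ge2k\psi\sqrt{\vartheta(2-\theta)} .
\end{gather*}
So it is enough to show that
\[
(3-2\theta)M+2\ep k\theta+2\sqrt{\vartheta(2-\theta)}-(2-\ep)\ge0 .
\]
The left-hand side is concave in $\theta\in[0,1]$, and we check the endpoints using \eqref{vt} and $M\ge\frac{27}8\ep^3$. At $\theta=1$ it is at least $\ep(1-\frac72\ep+\frac{27}8\ep^2)$, which is nonnegative because the quadratic has no real roots. At $\theta=0$, since $2\sqrt2>2.8$, it is at least
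\[
0.8-1.8\ep-2.1\ep^2+10\ep^3=\tfrac12(1-3\ep)^2(1+2\ep)+\big(0.3+0.2\ep-0.6\ep^2+\ep^3\big),
\]
which is positive for $\ep\le\frac23$.

\medskip\noindent\emph{Step 4: conclusion when $\sigma_2(f)<0$.}
Now $N=2k^2+4kz$ and $\tau=\ep+z$, with $z<0$. The expression $N+(\tau-M)(\tau-4)$ has $z$-derivative $2z-2\ep-M<0$, so it is at least its value at $z=0$.

Before rescaling, $(s-\ell_2)_+(s-\ell_3)\le(s-c)^2\le s^2(1-c/h)^2$ for $1\le s\le m$, because $f_2\ge|f_3|$. After rescaling this gives $\mathcal I\le k^2(m-1)^2/h^2\le k^2w^2$. By \eqref{D3},
\[
\Delta\ge2-8\ep+3\ep^2+\tfrac{27}8(1+w)\ep^3(4-\ep)-k^2w^2 .
\]
This is concave in $w$, and $0\le w\le k$ because $c/h\le1/m$. At $w=0$ it is a convex function of $\ep\in[0,\frac23]$, with value $0.0576$ and slope $0.016$ at $\ep=0.4$. So it is positive. At $w=k$ it equals
\[
1-4\ep-3\ep^2+\ep^3(4-\ep)\big[1+\tfrac{27}8(2-\ep)\big]\ge1-4\ep-3\ep^2+18\ep^3=(1-3\ep)^2(1+2\ep)\ge0 .
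\]
This completes the proof.
\end{proof}

\section{Upper bounds}\label{se:UB}
For a diagonal matrix $F$ with positive entries and $\det F\ge1$, let $\cW(F)$ be the infimum of $\int_{(0,1)^3}|Du|^2$ over the incompressible maps with boundary values $Fx$ and finitely many cavities described in Theorem \ref{th:UB}. It is a symmetric function of the entries of $F$, and $\cW(F)\le|F|^2$ if $\det F=1$.

We use the following operation repeatedly. Suppose that a one-to-one map is affine on a cell. We replace it there by a cavitating map with the same boundary values, whose image lies in the original image of the cell. The result is again one-to-one.

\subsection{Angle-preserving maps and lamination}
Let $P$ be a convex polyhedron, translated so that the origin is the centre of a largest inscribed ball, and let $p$ be its gauge function. For any matrix $F$ with $J=\det F\ge1$, put
\begin{equation}\label{ap}
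u_{P,F}(x):=J^{-1/3}F\,\big(p(x)^3+J-1\big)^{1/3}\frac x{p(x)} .
\end{equation}
This is the angle-preserving map of \cite[Section 4.1]{HS}, followed by a linear map of determinant one. It is incompressible, equals $Fx$ on $\partial P$, and opens the single cavity $(1-1/J)^{1/3}FP$. We have $|Du_{P,F}|\le C_P|F|/p$ and $\fint_Pp^{-2}=3$. Hence
\begin{equation}\label{apE}
\fint_P|Du_{P,F}|^2\le3C_P^2|F|^2 ,
\end{equation}
where $C_P$ depends only on the ratio of the diameter of $P$ to its inradius. In particular $\cW(F)\le C|F|^2$.

Any rectangular box is a union of cubes of side $\delta$ and of boxes with sides between $\delta$ and $2\delta$, the latter of total volume $O(\delta)$. Using \eqref{apE} on the latter, we see that on any box the average energy can be brought below $\cW(F)+\eta$, for any $\eta>0$.

\begin{lemma}\label{le:lam}
Let $A$ and $B$ be diagonal matrices with positive entries and determinant at least $1$, which differ only in the $i$-th entry. If $F=(1-\theta)A+\theta B$ with $0<\theta<1$, then
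\[
\cW(F)\le(1-\theta)\cW(A)+\theta\,\cW(B).
\]
\end{lemma}

\begin{proof}
Let $\varsigma\ge0$ be the $1$-periodic sawtooth function with $\varsigma(0)=0$ and slopes $A_{ii}-F_{ii}$ and $B_{ii}-F_{ii}$. Write $x'$ for the two coordinates other than $x_i$, and set
\[
u_n(x):=Fx+\min\big\{\varsigma(nx_i)/n,\ \dist(x',\partial(0,1)^2)\big\}\,e_i .
\]
Only the $i$-th component has been changed, and its $x_i$-derivative takes the values $A_{ii}$, $B_{ii}$ and $F_{ii}$. So $u_n$ is a piecewise affine homeomorphism with boundary values $Fx$ and $\det Du_n\ge1$.

Outside a boundary layer of width $O(1/n)$, the cube consists of boxes on which $Du_n$ equals $A$ or $B$, in the proportions $1-\theta$ and $\theta$. On these we insert nearly optimal maps for $A$ and $B$. We cut the layer along the grid of mesh $1/n$ and along the creases of $u_n$. This gives convex polyhedra of finitely many shapes, independent of $n$, on which $u_n$ is affine with bounded gradient. On these we insert the maps \eqref{ap}, at a total cost $O(1/n)$. Letting $n\to\infty$ proves the lemma.
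\end{proof}

\subsection{Proof of Theorem \ref{th:UB}}
The case $\det F=1$ is trivial. For diagonal $F$ with $\det F>1$, put
\[
e(F):=\frac{\cW(F)-Q(F)}{\det F-1}.
\]
We show that $e\le0$. We write \eqref{Q} as
\[
Q=\lambda_1^2+\lambda_2^2+\frac{\lambda_3}{\lambda_1\lambda_2}+2\Big(\lambda_2\lambda_3-\frac1{\lambda_1}\Big)\Big(2+\log\frac{\lambda_1}{\lambda_2}\Big).
\]
This expression is smooth, and affine in $\lambda_3$. Direct differentiation shows that $\partial_2Q=\partial_3Q$ where $\lambda_2=\lambda_3$, and that $\partial_1Q=\partial_3Q$ where $\lambda_1=\lambda_2=\lambda_3$.

Let $B$ be obtained from $F$ by increasing one of its smallest entries. Let $A$ be obtained by decreasing the same entry until $\det A=1$. Then $F=(1-\theta)A+\theta B$ with $\theta=(\det F-1)/(\det B-1)$. The function $Q$ is affine on the segment $[A,F]$; let $\tilde Q$ be the value at $B$ of its affine extension. Since $\cW(A)\le Q(A)$, Lemma \ref{le:lam} gives
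\[
e(F)\le e(B)+\frac{Q(B)-\tilde Q}{\det B-1}.
\]
The last term vanishes for the moves $(a,s,\tau)\to(a,s,s)$ with $\tau\le s\le a$. By the identities for the derivatives, it is $O(\delta^2)$ for the moves
\[
(a,s,s)\to(a,s+\delta,s)\quad(s+\delta\le a),\qquad(a,a,a)\to(a+\delta,a,a),
\]
uniformly on compact subsets of $\{\det>1\}$.

Given $T>\lambda_1$, we can pass from $F$ to $TI$ by $O(1/\delta)$ moves of these three kinds, with steps of size at most $\delta$ in the last two. Letting $\delta\to0$, we obtain
\[
e(F)\le e(TI)\le\frac{CT^2}{T^3-1}.
\]
Letting $T\to\infty$ gives $\cW(F)\le Q(F)$. This proves the theorem for the cube.

In general, we rotate the domain and the target to make $F$ diagonal. We then decompose $\Omega$ into dyadic cubes and use a scaled copy of the above map in each. \qed

\section{Proof of the convergence result and of Corollary \ref{co}}\label{se:rel}

\begin{proof}[Proof of Theorem \ref{th:rel}]
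i) We use the blow-up method \cite{FM}. Pass to a subsequence which attains the lower limit and along which $|Du_j|^2\dd x$ converges weakly to a measure. Let $x_0$ be a point where this measure has a finite density $\mathfrak e$, and where $u$ is differentiable in the $L^2$ sense, with gradient $\bar F$ and $\det\bar F\ge1$. Almost every point is of this kind, so it suffices to show that $\mathfrak e\ge Q(\bar F)$.

Rescaling around $x_0$ and taking a diagonal sequence, we obtain maps $v_j$ on the unit cube with
\[
\det Dv_j=1,\qquad v_j\to\bar Fx\ \text{in }L^2,\qquad\int|Dv_j|^2\to\mathfrak e .
\]
Divide the boundary layer of width $1/n$ into $n$ shells. On one of them $\int|Dv_j|^2\le C/n$. Interpolate between $v_j$ and $\bar Fx$ across that shell with a cut-off function. This gives $\tilde v_j\in\bar Fx+H^1_0$, equal to $v_j$ in the region enclosed by the shell. On the rest of the cube, the integral of $1+|D\tilde v_j|^2$ is at most $C/n+C_n\|v_j-\bar Fx\|_{L^2}^2$. By Proposition \ref{pr:cal},
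\[
Q(\bar F)\le\int\Phi(D\tilde v_j)\le\int|Dv_j|^2+\frac Cn+C_n\|v_j-\bar Fx\|_{L^2}^2 .
\]
We let $j\to\infty$ and then $n\to\infty$.

ii) Fix $\eta>0$. We first make $u$ affine almost everywhere. Cover half of the measure of $\Omega$ by finitely many small disjoint cubes. In each, use a cut-off to replace $u$ by its first-order Taylor polynomial on the concentric cube of half the side. If the cubes are small enough, this changes $u$ by less than $\eta/2$ in $C^1$. Repeat the procedure in the remaining open set, with errors $\eta/4,\eta/8,\dots$

The limit $v$ satisfies $v=u$ on $\partial\Omega$ and $\|v-u\|_{C^1}\le\eta$. It is affine on each of countably many disjoint cubes, of diameter less than $\eta$, which fill $\Omega$ up to a null set. For small $\eta$ it is one-to-one and $\det Dv>1$.

On each cube we replace $v$ by the map of Theorem \ref{th:UB}. The resulting map is incompressible, one-to-one a.e., and within $C\eta$ of $u$ in $L^\infty$. Its energy is at most $\int_\Omega Q(Dv)+\eta|\Omega|$. We let $\eta\to0$, and conclude by the continuity of $Q$ and part i).
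\end{proof}

\begin{proof}[Proof of Corollary \ref{co}]
By \eqref{Q}, $Q(F)=|F|^2+(J-1)\Pi(F)$, where
\[
\Pi(F)=\frac{4+2\log(\lambda_1/\lambda_2)}{\lambda_1}-\frac{\lambda_3^2}J
\]
is continuous. Moreover, $J-1=\cof F_0\cdot(F-F_0)+o(|F-F_0|)$. Hence
\[
\tfrac\mu2\big(Q(F)-Q(F_0)\big)-S\cdot(F-F_0)=\mu\big(\tfrac12\Pi(F_0)+q\big)(J-1)+o(|F-F_0|).
\]
So the state is stable if and only if $q\ge-\frac12\Pi(F_0)$. Since $t_3=\mu(\lambda_3^2-q)$, this is \eqref{crit}.
\end{proof}

\end{document}
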